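\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\g{\mathfrak g}
\def\t{\mathfrak t}
\def\la{\lambda}
\def\La{\Lambda}
\def\eps{\varepsilon}
\def\Oc{\mathcal O}
\def\Pc{\mathcal P}
\def\Dc{\mathcal D}
\def\Lc{\mathcal L}
\def\Xc{\mathcal X}
\def\Hom{\operatorname{Hom}}
\def\Sh{\operatorname{Sh}}

\begin{document}

\title[Pseudo-Anosov maps and the $R$-matrix]{Pseudo-Anosov dynamics on character varieties and the universal $R$-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any simple simply connected complex group. We prove that a pseudo-Anosov mapping class of a surface with boundary preserves no rational function on the variety of $G$-representations, other than functions of the peripheral holonomies. Consequently, it has Zariski dense orbits on every very general relative character variety. We deduce that the locally finite elements of $U_q(\g)^{\otimes n}$ commuting with the $R$-matrix of one pseudo-Anosov braid all come from the iterated coproduct and the center. The proof uses cluster theory to attach to each regular function a finite set of laminations which computes its degree in every ideal triangulation.
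\end{abstract}

\maketitle

\section*{Introduction}

In~\cite{SS19}, Schrader and Shapiro identified conjugation by the universal $R$-matrix in type $A$ with the cluster transformation of a half Dehn twist. The $R$-matrix of an arbitrary braid thereby becomes a mapping class acting on a quantum character variety. One can then ask how much of the Nielsen--Thurston theory of that braid is seen by the quantum group.

The first test is the existence of conserved quantities. The $R$-matrix of every pure braid commutes with the two subalgebras
$$
\Delta^{(n)}\big(U_q(\g)\big) \qquad\text{and}\qquad Z\big(U_q(\g)\big)^{\otimes n}
$$
of $U_q(\g)^{\otimes n}$. They quantize the holonomy along the boundary of a punctured disk and the conjugacy classes at its punctures. A reducible braid has further integrals, coming from its reducing curves. A pseudo-Anosov braid preserves no curve, and should have no others.

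For $\g=\mathfrak{sl}_2$ the functions on the character variety have a basis of multicurves, and the question is one about curves, see~\cite{CM12}. In higher rank multicurves are replaced by webs. These satisfy many linear relations, so a web that is stretched by a mapping class could still represent a function of small degree.

In this paper we show that this never happens, in any Dynkin type and any genus. Let $\Sigma$ be a surface with one boundary circle and any number of punctures. Call a function on $\Hom(\pi_1\Sigma,G)$ \emph{peripheral} if it is a polynomial in the holonomy along the boundary and the conjugacy classes at the punctures. Our first main result, Theorem~\ref{thm-growth}, says that for a pseudo-Anosov class $\varphi$ with dilatation $\La$, and for \emph{every} non-peripheral regular function $f$,
$$
C^{-1}\La^k\le\deg(\varphi^kf)\le C\La^k .
$$
Theorem~\ref{thm-dense} derives from this that all rational first integrals of $\varphi$ are peripheral, and that a very general orbit of $\varphi$ is Zariski dense in its level set. Our second main result, Theorem~\ref{thm-quantum}, is the same growth estimate for the $R$-matrix of a pseudo-Anosov braid. It answers the question above for the locally finite part of $U_q(\g)^{\otimes n}$.

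The action of the whole mapping class group has been studied at length. Its ergodicity for compact structure groups goes back to Goldman~\cite{Gol97} and to Pickrell and Xia~\cite{PX02}, and Zariski density of its orbits was investigated by Katzarkov, Pantev and Simpson~\cite{KPS03}. We borrow from the first two works the idea of replacing Dehn twists by twist flows and proving that these flows are infinitesimally transitive.

Less is known about a single mapping class. Goldman~\cite{Gol06} asked when a pseudo-Anosov class acts ergodically, and two kinds of obstruction have been found. One is analytic and comes from KAM theory~\cite{Bro98,FGLM24}. The other is algebraic: Saadi~\cite{Saa24} constructed rational functions on the $SU(2)$-representation variety of the closed surface of genus two that are invariant under pseudo-Anosov classes. Our theorem rules out the second kind for surfaces with boundary and very general peripheral data. The algebraic dynamics on the $SL_2$-character varieties of the four-punctured sphere was analyzed by Cantat and Loray~\cite{CL09}. Algebraic entropy, which measures the growth of the \emph{fastest} growing function, has been compared with topological entropy by Hadari~\cite{Had11} and studied for mutation loops by Ishibashi and Kano~\cite{IK21}. To exclude first integrals one has to control the \emph{slowest} growing function.

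This control is provided by Theorem~\ref{thm-shadow}. It attaches to each regular function on a $G$-character variety a finite set of ordinary laminations, its \emph{shadow}, whose intersection numbers with any triangulation give the exact degree of the function. We obtain the shadow by expanding the function in the theta basis of~\cite{GHKK18,GS19} and restricting each basis element \emph{separately} to the principal $PGL_2$-locus. The function itself may vanish on this locus, but positivity prevents a theta function from losing any of its degree there.

Let us also say what we do not prove. We make no claim about ergodicity, about closed surfaces, or about special values of the peripheral data. The exact degree formula is established only at $q=1$. The question raised in~\cite{SS19} about the Littlewood--Richardson rule is not addressed.

The paper is arranged as follows. Section~\ref{sect-rep} sets up representation varieties, and Section~\ref{sect-cluster} lists the facts we use about cluster coordinates. Shadows are constructed in Section~\ref{sect-shadow}. In Section~\ref{sect-twist} we find the functions invariant under all twist flows. The classical results are proved in Section~\ref{sect-pA} and the quantum ones in Section~\ref{sect-R}. Section~\ref{sect-example} compares them with the rank one case.

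\section{Representation varieties}
\label{sect-rep}

Let $G$ be a simple simply connected complex group of rank $r$ with Lie algebra $\g$. We fix a maximal torus $T$ with Lie algebra $\t$ and opposite maximal unipotent subgroups $U_\pm$. For a dominant weight $\la$ we write $V(\la)$ for the irreducible module, $C(\la)\subset\Oc(G)$ for the span of its matrix coefficients, and $|\la|=\langle\la,\rho^\vee\rangle$.

The \emph{degree} of a nonzero $f\in\Oc(G^N)$ is the largest value of $|\la_1|+\dots+|\la_N|$ for which $f$ has a nonzero component in $C(\la_1)\otimes\dots\otimes C(\la_N)$. Functions of bounded degree form a finite dimensional space, stable under conjugation. The associated graded algebra is a domain~\cite{Pop86}, so $\deg(ff')=\deg f+\deg f'$. Pulling back along a map given by words of length at most $m$ multiplies degrees by at most $m$. We also recall that $\Oc(G^N)$ is factorial and that its units are constant~\cite{Pop74}.

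Let $\Sigma$ be an oriented surface of genus $p$ with one boundary circle and $n$ punctures. We always assume that $p\ge1$ or $n\ge3$. The fundamental group $\pi$, based on the boundary, is free on $N=2p+n$ standard generators, and the boundary loop is
$$
\partial=[a_1,b_1]\cdots[a_p,b_p]\,x_1\cdots x_n .
$$
Mapping classes fix the boundary pointwise. They act on $X=\Hom(\pi,G)=G^N$, and on functions by $(\varphi f)(\varrho)=f(\varrho\circ\varphi)$. Consider the map
$$
\Pi\colon X\longrightarrow Y=G\times(G/\!/G)^n,\qquad
\varrho\longmapsto\big(\varrho(\partial),[\varrho(x_1)],\dots,[\varrho(x_n)]\big).
$$
Elements of $\Pc=\Pi^*\Oc(Y)$ are called \emph{peripheral}. They are fixed by every mapping class which fixes each puncture.

\begin{lemma}
\label{lem-Gauss}
There is a rational map $u\colon G\times T\dashrightarrow U_+$, whose domain meets every $G\times\{t\}$, such that $u g u^{-1}\in U_-tU_+$. In particular, $U_+U_-tU_+$ is dense in $G$ for every $t$.
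\end{lemma}

\begin{proof}
The set $U_-tU_+$ is defined by prescribing the values of the $r$ principal minors $\Delta_{\omega_i,\omega_i}$. Conjugation by $\exp(se_i)$ adds $s\Delta_{s_i\omega_i,\omega_i}$ to the $i$-th of them and preserves the others. We can therefore adjust the minors one at a time. The resulting map is defined at the points of $U_-tU_+$ where all $\Delta_{s_i\omega_i,\omega_i}$ are nonzero.
\end{proof}

\begin{lemma}
\label{lem-closed}
The map $\Pi$ is dominant, and a regular function on $X$ which is algebraic over $\Pc$ belongs to $\Pc$.
\end{lemma}

\begin{proof}
Pull $\Pi$ back to $Y'=G\times(T^{\rm reg})^n$. The total space becomes $G^{2p}\times(G/T\times T^{\rm reg})^n$, which is smooth and irreducible. We construct a rational section over a point $(g,t_1,\dots,t_n)$.

If $p=0$, put $\varrho(x_j)=t_j$ for $j\ge3$. By Lemma~\ref{lem-Gauss} the element $g'=g(t_3\cdots t_n)^{-1}$ is conjugate to a product $(u_-t_1)(t_2u_+)$, and the two factors give $\varrho(x_1)$ and $\varrho(x_2)$.

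If $p\ge1$, put $\varrho(x_j)=t_j$ for all $j$ and $\varrho(a_j)=\varrho(b_j)=1$ for $j\ge2$. Fix a regular $\tau\in T$. Then $g'=g(t_1\cdots t_n)^{-1}$ is conjugate to a product $(u_-\tau)(\tau^{-1}u_+)$. The factors are conjugate to $\tau$ and $\tau^{-1}$ by unipotent elements depending polynomially on $u_\mp$, so $g'$ is written rationally as a commutator.

The generic fiber over $Y'$ is thus smooth and connected and has a rational point, so it is geometrically irreducible. Hence $\C(Y)$ is algebraically closed in $\C(X)$, and a function $f$ as in the statement equals $\Pi^*(v/w)$ with $v,w\in\Oc(Y)$ coprime.

By a theorem of Ellers and Gordeev~\cite{EG}, every noncentral element of $G$ is conjugate into $U_-tU_+$, for any $t\in T$. The above construction therefore gives a preimage whenever $g'$ is noncentral, and the complement of $\Pi(X)$ has codimension at least two. As $v$ vanishes on $\{w=0\}\cap\Pi(X)$, the function $w$ is a unit.
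\end{proof}

\section{Cluster coordinates}
\label{sect-cluster}

In this section and the next, $S$ is a closed oriented surface with at least three punctures, and a \emph{triangulation} is an ideal triangulation without self-folded triangles. Let $\Xc$ be the moduli space of $G_{\rm ad}$-local systems on $S$ with a flat flag near each puncture~\cite{FG06}.

Given a triangulation $\Delta$, a generic point of $\Xc$ is assembled from a triple of flags for each triangle and a gluing element $g_e$ for each edge $e$. If $e$ separates the triangles $t$ and $t'$, then $g_e$ carries the two flags of $t'$ at the ends of $e$ to those of $t$. It can be multiplied on the left by any element of the maximal torus fixing the latter pair. We define the simple roots $\alpha_i$ of that torus using the flag at the initial point of $e$ in the oriented boundary of $t$.

We shall use the following four results.

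\smallskip
(C1) \emph{Charts}~\cite{FG06,GS19}. The space $\Xc$ has a cluster structure in which every triangulation, together with auxiliary choices, gives a cluster chart. The coordinates attached to a triangle depend only on its triple of flags. Each edge carries $r$ coordinates $X_{e,i}$, and replacing $g_e$ by $hg_e$ multiplies $X_{e,i}$ by $\alpha_i(h)$.

\smallskip
(C2) \emph{Theta functions}~\cite{GHKK18,GS19,She22}. The algebra $\Oc(\Xc)$ coincides with the algebra of universally Laurent elements and has a basis $\Theta$ independent of the chart. In each chart, every $\theta\in\Theta$ has nonnegative coefficients and a \emph{leading monomial}, whose exponents are coordinatewise at least those of all its other monomials. Distinct elements of $\Theta$ have distinct leading monomials.

\smallskip
(C3) \emph{The principal locus}~\cite{FG06}. The principal homomorphism $PGL_2\to G_{\rm ad}$ induces a morphism $\iota\colon\Xc_{PGL_2}\to\Xc$ taking positive points to positive points. There is only one generic configuration of three flags for $PGL_2$, and its torus maps to $G_{\rm ad}$ by $\rho^\vee$. Hence $\iota^*$ takes the triangle coordinates to positive constants, and $X_{e,i}$ to a positive multiple of the shear coordinate $x_e$.

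\smallskip
(C4) \emph{Laminations}~\cite[Section 12]{FG06}. A \emph{lamination} is a finite collection of disjoint essential simple closed curves with rational weights, which are positive unless the curve surrounds a puncture. The algebra $\Oc(\Xc_{PGL_2})$ has a basis of functions $\mathbb I(\ell)$, indexed by the laminations whose weighted intersection numbers $i(\ell,e)$ with all edges are integers. In every triangulation, $\mathbb I(\ell)$ has the leading monomial $\prod_ex_e^{i(\ell,e)}$.

\smallskip
Our weights in (C4) are half of those in~\cite{FG06}. Conventions in the literature also differ by inverting all coordinates at once. This does not affect what follows: Proposition~\ref{prop-degree} is proved for both signs, and in (C4) the inversion only changes the signs of the weights at the punctures.

\section{The shadow of a regular function}
\label{sect-shadow}

A function $F\in\Oc(\Hom(\pi_1S,G))^G$ can be regarded as a function of the holonomies $g_e$ across the edges of a triangulation $\Delta$. We denote its degree in these variables by $\deg_\Delta F$, and set $i(\ell,\Delta)=\sum_ei(\ell,e)$.

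\begin{theorem}
\label{thm-shadow}
For every nonzero $F\in\Oc(\Hom(\pi_1S,G))^G$ there is a finite set $\Sh(F)$ of laminations such that
$$
\deg_\Delta F=\max_{\ell\in\Sh(F)}i(\ell,\Delta)
$$
for all triangulations $\Delta$.
\end{theorem}

We call $\Sh(F)$ the \emph{shadow} of $F$. For a Laurent polynomial in a chart of $\Delta$, let $d_\Delta$ denote its top total degree in the edge coordinates. The first step of the proof is to compare the two degrees.

\begin{prop}
\label{prop-degree}
If $F$ descends to $G_{\rm ad}$, then $d_\Delta(F)=\deg_\Delta F$.
\end{prop}

\begin{proof}
By the Peter--Weyl theorem, $F=\sum F_{\vec\la}$, where $\vec\la=(\la_e)$ assigns a dominant weight to each edge. The component $F_{\vec\la}$ is an element of $\bigotimes_tI_t$, where $I_t$ is the space of invariant trilinear forms on the three modules attached to the sides of $t$.

Replace each $g_e$ by $h_eg_e$. The characters of $h_e$ which occur in $F_{\vec\la}$ are weights of $V(\la_e)$. Scaling all edge coordinates by $s$ amounts to taking $h_e=\rho^\vee(s)$, so $d_\Delta(F)\le\deg_\Delta F$.

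Now take a nonzero component with $\sum|\la_e|$ maximal. No other component contains the character $\prod_eh_e^{\la_e}$. Its coefficient is obtained by replacing each $h_e$ with the projection onto the highest weight line. This inserts into the form on $t$ a vector spanning the line stable under the flag at the initial point of $e$. Into the form on $t'$ it inserts a covector spanning the line stable under the flag at the other end of $e$, which is the initial point of $e$ in the boundary of $t'$.

In every triangle the three sides thus use three different flags. A nonzero invariant trilinear form does not vanish on the highest weight lines of a generic triple of flags, and the triples in different triangles vary independently. So the coefficient is nonzero, which gives the reverse inequality. With lowest weights and terminal points in place of highest weights and initial points, the same argument applies to the inverted coordinates.
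\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-shadow}]
We start with an observation. If Laurent polynomials $P_j$ have pairwise distinct leading monomials and all $c_j$ are nonzero, then
\begin{equation}
\label{no-cancel}
d_\Delta\Big(\sum c_jP_j\Big)=\max_jd_\Delta(P_j).
\end{equation}
Indeed, among the leading monomials of the largest edge degree, take one with the largest total degree in all coordinates. It cannot occur in any other $P_j$.

Suppose first that $F$ descends to $G_{\rm ad}$, and expand it in the basis $\Theta$. For each $\theta$ that occurs, expand $\iota^*\theta$ in the basis (C4). Let $\Sh(F)$ be the set of all laminations obtained in this way. It is finite and does not depend on a triangulation. By the positivity in (C2) and (C3), no terms cancel under $\iota^*$, so that $d_\Delta(\iota^*\theta)=d_\Delta(\theta)$. Using Proposition~\ref{prop-degree} and applying~\eqref{no-cancel} twice, we get
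$$
\deg_\Delta F=\max_\theta d_\Delta(\theta)=\max_\theta d_\Delta(\iota^*\theta)=\max_{\ell\in\Sh(F)}i(\ell,\Delta).
$$

In general, decompose $F=\sum F_\chi$ into eigenvectors of the finite group $\Hom(\pi_1S,Z(G))$. Each Peter--Weyl component lies in one eigenspace, so $\deg_\Delta F=\max_\chi\deg_\Delta F_\chi$. For $m=|Z(G)|$ the function $F_\chi^m$ descends to $G_{\rm ad}$ and has degree $m\deg_\Delta F_\chi$. We may thus take $\Sh(F)=\bigcup_\chi\frac1m\Sh(F_\chi^m)$.
\end{proof}

\section{Twist flows}
\label{sect-twist}

We return to the surface $\Sigma$. Let $\gamma\subset\Sigma$ be an essential simple closed curve, possibly parallel to the boundary, and let $T_\gamma$ be its Dehn twist. The goal of this section is the following statement.

\begin{theorem}
\label{thm-twist}
Let $f\in\Oc(X)$. If the sequence $\deg(T_\gamma^kf)$ is bounded for every $\gamma$, then $f$ is peripheral.
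\end{theorem}

If $z\in G$ centralizes $\varrho(\gamma)$, we can cut the local system along $\gamma$ and reglue it using $z$, see~\cite{Gol86}. The result $\varrho_z$ depends regularly on $z$, and $z=\varrho(\gamma)^k$ gives $\varrho\circ T_\gamma^{\pm k}$. For a class function $\kappa$ on $G$, the gradient $\nabla\kappa(g)\in\g$ centralizes $g$. Differentiating $\varrho_z$ in the direction $\nabla\kappa(\varrho(\gamma))$ we obtain a regular vector field on $X$, called a \emph{twist field}. Twist fields are tangent to the fibers of $\Pi$. Let $\Dc$ be the distribution spanned by them and their iterated brackets.

Theorem~\ref{thm-twist} follows from Propositions~\ref{prop-flow} and~\ref{prop-trans} below. Together they show that $df$ vanishes on $\ker d\Pi$ at a generic point, so $f$ is algebraic over $\Pc$ and Lemma~\ref{lem-closed} applies.

\begin{prop}
\label{prop-flow}
If $\deg(T_\gamma^kf)$ is bounded, then $f$ is annihilated by the twist fields of $\gamma$.
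\end{prop}

\begin{proof}
The functions $T_\gamma^kf$ span a finite dimensional space. Hence for each $\varrho$ the sequence $f(\varrho_{\varrho(\gamma)^k})$ is a linear combination of sequences $k^j\xi^k$, where $\xi$ runs over a finite set $\Xi\ni1$ independent of $\varrho$.

The map $\varrho\mapsto\varrho(\gamma)$ is dominant~\cite{Bor83}. For very general $\varrho$ the element $\varrho(\gamma)$ therefore lies in a maximal torus and satisfies $\chi(\varrho(\gamma))\notin\Xi$ for all its nontrivial characters $\chi$. On this torus write $f(\varrho_z)=\sum_\chi c_\chi\chi(z)$. The numbers $\chi(\varrho(\gamma))$ are pairwise distinct, so setting $z=\varrho(\gamma)^k$ shows that $c_\chi=0$ for all nontrivial $\chi$.
\end{proof}

\begin{prop}
\label{prop-trans}
At a generic point of $X$ we have $\Dc=\ker d\Pi$.
\end{prop}

We prove this for punctured disks, then for the torus with one hole, and then in general. In the first two cases we rescale near the trivial representation. If rescaled analytic vector fields converge, so do their brackets, and the rank of the limiting distribution is a lower bound for the generic rank of $\Dc$. We write $A_\alpha$ for the root coordinates of $A\in\g$. We shall use the fact that a function $\alpha\mapsto z_\alpha$ on the roots with
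\begin{equation}
\label{additive}
z_{-\alpha}=-z_\alpha,\qquad z_{\alpha+\beta}=z_\alpha+z_\beta\quad\text{whenever $\alpha+\beta$ is a root},
\end{equation}
has the form $z_\alpha=\alpha(s)$ for some $s\in\t$.

\begin{lemma}
\label{lem-disk}
Proposition~\ref{prop-trans} holds for $p=0$.
\end{lemma}

\begin{proof}
We need to show that $\Dc$ has rank $(n-1)\dim\g-nr$. Choose class functions whose Taylor series at the identity start with the basic invariant polynomials $P_1,\dots,P_r$ on $\g$. Put $\varrho(x_1)=\exp(\eps A^1)$ and $\varrho(x_j)=\exp(\eps^2A^j)$ for $j\ge2$, divide each twist field by a suitable power of $\eps$, and let $\eps\to0$.

The curve around the first $j$ punctures gives the fields $\delta A^l=[\nabla P_i(A^1),A^l]$ for $l\le j$. The curve around the punctures $j$ and $j+1$, where $j\ge2$, gives the Hamiltonian field of $(A^j,A^{j+1})$ for the Lie--Poisson bracket. All these fields fix $A^1$, which we take to be a regular element of $\t$. The vectors $\nabla P_i(A^1)$ then span $\t$.

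Thus we obtain the Hamiltonian fields of a Lie algebra $\mathfrak L$ of functions of $A^2,\dots,A^n$. It contains all Cartan coordinates of each $A^j$, as well as the functions $(A^j,A^{j+1})$. Taking weight components, we see that it contains all the products $A^j_\alpha A^{j+1}_{-\alpha}$.

Let $\delta$ be a tangent vector at a generic point which annihilates $\mathfrak L$. It does not change the Cartan coordinates, and the numbers $z^j_\alpha=\delta\log A^j_\alpha$ satisfy $z^{j+1}_{-\alpha}=-z^j_\alpha$. Write $A=A^2$, $B=A^3$, $z=z^2$ and $u_\alpha=A_\alpha B_{-\alpha}$. If $\alpha+\beta$ is a root, then
$$
\{u_\alpha,u_\beta\}=N_{\alpha,\beta}\,A_{\alpha+\beta}B_{-\alpha}B_{-\beta}+N_{-\alpha,-\beta}\,A_\alpha A_\beta B_{-\alpha-\beta}
$$
with nonzero structure constants. The logarithmic derivatives of the two terms along $\delta$ are $\pm(z_{\alpha+\beta}-z_\alpha-z_\beta)$. The terms are different at a generic point, so this number vanishes. In the same way, the bracket
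$$
\{u_\alpha,u_{-\alpha}\}=h_\alpha(A)B_\alpha B_{-\alpha}-A_\alpha A_{-\alpha}h_\alpha(B)
$$
gives $z_\alpha+z_{-\alpha}=0$.

By~\eqref{additive}, the vector $\delta$ is tangent to the orbit of the diagonal torus. So the differentials of $\mathfrak L$ span a space of dimension at least $(n-1)\dim\g-r$. The Poisson tensor has a kernel of dimension $(n-1)r$, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem-torus}
Proposition~\ref{prop-trans} holds for $p=1$ and $n=0$.
\end{lemma}

\begin{proof}
Here the required rank is $\dim\g$. Put $\varrho(a_1)=\exp(\eps A)$ and $\varrho(b_1)=\exp(\eps B)$. The rescaled twist fields of $a_1$ and $b_1$ converge to the Hamiltonian fields of $P_i(A)$ and $P_i(B)$ on the symplectic space $\g\times\g$. Near a generic point, let $\mathcal F$ be the algebra of analytic functions of these Hamiltonians and their iterated brackets. It is closed under the Poisson bracket.

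We use the spin Calogero--Moser coordinates on the quotient by $G$, see for example~\cite{Res03}. Conjugate $A$ to $h\in\t$, let $y$ be the Cartan part of $B$, and put $J=[A,B]$. Then $h$ and $y$ are canonically conjugate and commute with the $T$-invariant functions of $J$. The brackets of the latter are, up to sign, the Lie--Poisson ones. Moreover,
$$
(B,B)=(y,y)-\sum_\alpha\frac{J_\alpha J_{-\alpha}}{\alpha(h)^2}.
$$
The algebra $\mathcal F$ contains $h$, hence $y$, and hence the last sum together with all its derivatives in $h$. The functions $\alpha(h)^{-2}$ with $\alpha>0$ are linearly independent, so $\mathcal F$ contains each $w_\alpha=J_\alpha J_{-\alpha}$.

Let $\delta$ annihilate $\mathcal F$, and put $z_\alpha=\delta\log J_\alpha$. Then $\delta h=\delta y=0$ and $z_{-\alpha}=-z_\alpha$. Suppose that $\alpha+\beta$ is a root. The bracket $\{w_\alpha,w_\beta\}$ contains the monomials $J_{\alpha+\beta}J_{-\alpha}J_{-\beta}$ and $J_{-\alpha-\beta}J_\alpha J_\beta$ with nonzero coefficients. Its only other terms are the analogous pair for $\alpha-\beta$, if that is a root.

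If $\alpha$ is long, then $\alpha-\beta$ is not a root, and we get $z_{\alpha+\beta}=z_\alpha+z_\beta$ as in the previous lemma. This covers every triple of roots with zero sum which contains a long root. If $\alpha$, $\beta$ and $\alpha+\beta$ are all short, then $\alpha-\beta$ is long or is not a root. The extra pair is then annihilated by $\delta$, and we reach the same conclusion.

By~\eqref{additive}, the vector $\delta$ is tangent to the $G$-orbit. The differentials of $\mathcal F$ therefore span a space of dimension $\dim\g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-trans}]
It remains to treat $p\ge1$ and $N\ge3$. Let $\varrho$ be generic. The space $\ker d\Pi$ is the image of the compactly supported cohomology $H^1_c$ of the interior of $\Sigma$ with coefficients in $\g$. By Poincar\'e duality this cohomology is $H_1(\Sigma;\g)$.

Let $\Sigma_0\subset\Sigma$ be a one-holed torus whose fundamental group is a free factor of $\pi$. Twists inside $\Sigma_0$ change only the restriction of $\varrho$ to $\Sigma_0$. By Lemma~\ref{lem-torus}, $\Dc$ contains the image of $H_1(\Sigma_0;\g)$. It suffices to show that these spaces span $H_1(\Sigma;\g)$.

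For a free group with basis $y_j$, the first homology is the space of tuples $(v_j)$ with $\sum(y_j-1)v_j=0$. Since $(a_1-1)\g+(b_1-1)\g=\g$, the space $H_1(\Sigma;\g)$ is spanned by the homology of the subgroups $\langle a_1,b_1,x\rangle$, where $x$ runs over the other standard generators. Each of them is the fundamental group of an embedded torus with two holes.

Such a torus retracts onto three loops $y_1,y_2,y_3$, any two of which span a one-holed torus. We have $(y_j-1)\g=\t_j^\perp$, where $\t_1,\t_2,\t_3$ are three generic Cartan subalgebras. Their sum is direct. To see this, take $\t$ and its conjugates by $\exp(\eps\sum e_i)$ and $\exp(\eps\sum f_i)$, and let $\eps\to0$.

Hence $\g$ has a basis in which all three $\t_j^\perp$ are coordinate subspaces. Every relation $w_1+w_2+w_3=0$ with $w_j\in\t_j^\perp$ is then a sum of two-term relations. So the homology of $\langle y_1,y_2,y_3\rangle$ is spanned by that of the subgroups $\langle y_i,y_j\rangle$.
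\end{proof}

\section{Pseudo-Anosov mapping classes}
\label{sect-pA}

A mapping class of $\Sigma$ is called pseudo-Anosov if it becomes so when the boundary is collapsed to a puncture. We can now state our first main result.

\begin{theorem}
\label{thm-growth}
Let $\varphi$ be pseudo-Anosov with dilatation $\La$. For every $f\in\Oc(X)\setminus\Pc$ there is a constant $C>0$ such that
$$
C^{-1}\La^k\le\deg(\varphi^kf)\le C\La^k\qquad\text{for all }k\ge0.
$$
\end{theorem}

\begin{proof}
Form a surface $S$ by gluing a disk with three punctures to the boundary of $\Sigma$, and extend $\varphi$ by the identity. Then $\pi_1S$ is the free product of $\pi$ with a free group of rank two, on which $\varphi$ acts trivially. We need two facts from Nielsen--Thurston theory, see~\cite{FLP79}.

\begin{enumerate}
\item[1)] For any closed curve $c$ in $S$, the length of $\varphi^k(c)$ is $O(\La^k)$.
\item[2)] Let $\delta\subset\Sigma$ be an essential simple closed curve not parallel to a puncture or to the boundary. Then $\La^{-k}\varphi^{-k}(\delta)$ converges to a nonzero measured lamination $\mu$ which fills $\Sigma$.
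\end{enumerate}

Applying the first fact to the product of $x\in\pi$ with one of the two new generators, we see that the word length of $\varphi^k(x)$ is $O(\La^k)$. This gives the upper bound.

For the lower bound, note that the degree filtration, the subalgebra $\Pc$ and the action of mapping classes are all compatible with conjugation by $G$. Decomposing the $G$-module generated by $f$, we may assume that this module $M$ is irreducible. The group $G_{\rm ad}$ has a closed free orbit in $G^2$, so $M^*$ embeds in $\Oc(G^2)$. Let
$$
F\in M\otimes M^*\subset\Oc(\Hom(\pi_1S,G))
$$
be the canonical invariant element, and fix a triangulation $\Delta$ of $S$. For a mapping class $\psi$ of $\Sigma$, the difference $\deg(\psi F)-\deg(\psi f)$ does not depend on $\psi$. After a choice of gauge, the generators and the edge holonomies are fixed words in one another. Hence, by Theorem~\ref{thm-shadow},
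\begin{equation}
\label{compare}
1+\deg(\psi f)\;\asymp\;1+\deg_\Delta(\psi F)=1+\max_{\ell\in\Sh(F)}i(\psi\ell,\Delta),
\end{equation}
with constants independent of $\psi$. Curves around punctures make a bounded contribution to the right-hand side.

Suppose that some lamination in $\Sh(F)$ has a component $c$ with $i(c,\mu)>0$. There is a constant $C'$ such that $i(c',\delta)\le C'\,i(c',\Delta)$ for all curves $c'$. Therefore
$$
C'\,i(\varphi^kc,\Delta)\ge i(c,\varphi^{-k}\delta)\sim\La^k\,i(c,\mu),
$$
and the lower bound follows from~\eqref{compare}.

Otherwise, since $\mu$ fills $\Sigma$, every component of every lamination in $\Sh(F)$ surrounds a puncture or can be moved off $\Sigma$. All these laminations are then fixed by each Dehn twist $T_\gamma$ with $\gamma\subset\Sigma$. By~\eqref{compare} the degrees of $T_\gamma^kf$ are bounded, and Theorem~\ref{thm-twist} gives $f\in\Pc$, contrary to the assumption.
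\end{proof}

\begin{theorem}
\label{thm-dense}
Let $\varphi$ be pseudo-Anosov and fix each puncture.
\begin{enumerate}
\item[1)] Every $\varphi$-periodic hypersurface in $X$ is the zero set of a peripheral function, and $\C(X)^\varphi=\Pi^*\C(Y)$.
\item[2)] For all $\varrho$ outside a countable union of hypersurfaces in $X$, the set $\{\varrho\circ\varphi^k\mid k\ge0\}$ is Zariski dense in the fiber $\Pi^{-1}(\Pi(\varrho))$.
\end{enumerate}
\end{theorem}

\begin{proof}
The ring $\Oc(X)$ is factorial with constant units. The equation of a periodic hypersurface is therefore an eigenvector of a power of $\varphi$. The numerator and denominator of an invariant rational function, written in lowest terms, are eigenvectors of $\varphi$. Such functions have orbits of bounded degree, so they are peripheral by Theorem~\ref{thm-growth}.

The passage from 1) to 2) is an instance of a theorem of Amerik and Campana~\cite{AC08}; here is a direct argument. Choose $f_1,f_2,\ldots\in\Oc(X)$ forming a basis of $\Oc(X)\otimes_{\Oc(Y)}\C(Y)$. For $y\in Y$ outside countably many hypersurfaces, their restrictions span the functions on $\Pi^{-1}(y)$. By 1) they are linearly independent over the constants of the difference field $(\C(X),\varphi)$. Thus all the Casorati determinants
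$$
\det\big(\varphi^{i-1}f_j\big)_{1\le i,j\le m}
$$
are nonzero. If none of them vanishes at $\varrho$, then no nontrivial linear combination of the $f_j$ vanishes on the forward orbit of $\varrho$.
\end{proof}

For general $y$, the image of $\Pi^{-1}(y)$ in $X/\!/G$ is the relative character variety with the corresponding conjugacy classes. If $K\subset G$ is a maximal compact subgroup, then a hypersurface meets $K^N$ in a set of measure zero. This gives the following.

\begin{cor}
Every pseudo-Anosov class fixing the punctures has a Zariski dense orbit on each very general relative $G$-character variety of $\Sigma$. The orbit of Haar-almost every $K$-representation is Zariski dense in its relative character variety.
\end{cor}

\section{The $R$-matrix of a pseudo-Anosov braid}
\label{sect-R}

Now let $\Sigma$ be a disk with $n\ge3$ punctures, so that its mapping class group is the braid group $B_n$. Let $U_q$ be the simply connected form of $U_q(\g)$ over $\Bbbk=\C(q^{1/D})$, where $D=|Z(G)|$.

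The group $\pi$ is a subgroup of the pure braid group on $n+1$ strands, in which the zeroth strand moves and the others stand still. Color the zeroth strand by $V(\la)$. The $R$-matrix then assigns to each $x\in\pi$ a matrix
$$
M^\la(x)\in\operatorname{End}V(\la)\otimes U_q^{\otimes n},
$$
and $x\mapsto M^\la(x)$ is a homomorphism. Let $\Lc\subset U_q^{\otimes n}$ be the subalgebra generated by the entries of these matrices. Conjugation by the $R$-matrix of a braid $b$, including the permutation of tensor factors, preserves $\Lc$ and takes $M^\la(x)$ to $M^\la(b(x))$.

The algebra $\Lc$ is the graph algebra of~\cite{AGS95}, embedded in $U_q^{\otimes n}$ by the map of Alekseev~\cite{Ale94}. We use the following of its properties, for which we refer to~\cite{BR22}.

\smallskip
(Q1) The ordered products of one entry from each of $M^{\la_1}(x_1),\dots,M^{\la_n}(x_n)$ form a basis of $\Lc$. Giving such a product the degree $\sum|\la_i|$ defines an algebra filtration, in which the entries of $M^\la(x_i^{-1})$ have degree at most $|\la|$.

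\smallskip
(Q2) Let $\mathcal A\subset\Bbbk$ be the local ring at $q^{1/D}=1$, and take entries with respect to bases of the standard $\mathcal A$-forms of the modules. The $\mathcal A$-span $\Lc_{\mathcal A}$ of the basis (Q1) is a subalgebra containing the entries of all $M^\la(x)$. Its reduction at $q=1$ is $\Oc(X)$, with $M^\la(x)$ reducing to the matrix of $\varrho(x)$.

\smallskip
(Q3) The algebra $\Lc$ is the locally finite part of $U_q^{\otimes n}$ for the adjoint action of $\Delta^{(n)}(U_q)$.

\smallskip
The entries of the matrices $M^\la(\partial)$ span the subalgebra $\Delta^{(n)}(U_q^{\rm lf})$, where $U_q^{\rm lf}$ is the locally finite part of $U_q$. The quantum traces of the matrices $M^\la(x_i)$ span the center of the $i$-th tensor factor. We put
$$
\Pc_q=\Delta^{(n)}\big(U_q^{\rm lf}\big)\cdot Z(U_q)^{\otimes n}.
$$
This subalgebra is fixed pointwise by all pure braids. Here is our second main result.

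\begin{theorem}
\label{thm-quantum}
Let $b\in B_n$ be pseudo-Anosov with dilatation $\La$. For every $u\in\Lc\setminus\Pc_q$ there is a constant $C>0$ such that
$$
C^{-1}\La^k\le\deg(b^ku)\le C\La^k\qquad\text{for all }k\ge0.
$$
\end{theorem}

To pass from $q=1$ to generic $q$ we need to know the degrees of peripheral functions. Write $g_i=\varrho(x_i)$, and let $\chi_\nu$ be the character of $V(\nu)$.

\begin{lemma}
\label{lem-periph}
Let $f=\sum c_{\la,\vec\nu}(g_1\cdots g_n)\,\chi_{\nu_1}(g_1)\cdots\chi_{\nu_n}(g_n)$ with $c_{\la,\vec\nu}\in C(\la)$. Then $\deg f$ is the maximum of $n|\la|+\sum|\nu_i|$ over the nonzero terms.
\end{lemma}

\begin{proof}
Let $d$ be this maximum. Clearly $\deg f\le d$. Substitute $g_i=v_i\,s^{2\rho^\vee}w_i$ with $v_i,w_i\in G$. The result has degree at most $2\deg f$ in $s$, so it suffices to show that the coefficient of $s^{2d}$ is nonzero.

Put $y_i=w_iv_i$ and $y_i'=w_iv_{i+1}$. Together with $v_1$, these are independent variables in $G$. Let $t_i$ and $t_i'$ be the torus parts of $y_i$ and $y_i'$ in the decomposition $U_-TU_+$. The coefficient in question is
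$$
\sum \bar c_{\la,\vec\nu}(v_1,w_n)\,(t_1'\cdots t_{n-1}')^\la\,t_1^{\nu_1}\cdots t_n^{\nu_n},
$$
summed over the terms attaining the maximum. Here $\bar c(v,w)$ is obtained from $c(vgw)$ by replacing $g$ with the projection onto the highest weight line. The map $c\mapsto\bar c$ is injective on $C(\la)$.

Now fix $v_1$ and all the torus parts. We have
$$
w_nv_1=y_n(y'_{n-1})^{-1}y_{n-1}\cdots y_2(y_1')^{-1}y_1 .
$$
The product of the last three factors ranges over a set containing $U_+U_-tU_+$ for some $t$, which is dense by Lemma~\ref{lem-Gauss}. So $v_1$, $w_n$ and the torus parts are algebraically independent, and the coefficient is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-quantum}]
By (Q1), the entries of $M^\la(x)$ have degree at most $|\la|$ times the word length of $x$. The upper bound follows as in Theorem~\ref{thm-growth}.

Suppose the lower bound fails, so that $\deg(b^{k_j}u)=o(\La^{k_j})$ along some sequence $k_j\to\infty$. Let $W\subset\Lc$ be the subspace of all elements satisfying this estimate. Denote by $W_d$ and $\Pc_d$ the parts of $W$ and $\Pc$ of degree at most $d$.

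By (Q2), reduction at $q=1$ commutes with the action of $B_n$ and does not increase degrees. Theorem~\ref{thm-growth} then shows that $W_d\cap\Lc_{\mathcal A}$ reduces into $\Pc_d$. This lattice is saturated in $\Lc_{\mathcal A}$, so
$$
\dim_\Bbbk W_d\le\dim_\C\Pc_d .
$$
On the other hand, by Lemma~\ref{lem-periph}, the space $\Pc_d$ has a basis of products of a matrix entry of $g_1\cdots g_n$ with characters of the $g_i$, subject to $n|\la|+\sum|\nu_i|\le d$. The corresponding products of an entry of $M^\la(\partial)$ with quantum traces lie in $W_d\cap\Pc_q$. They are linearly independent because their reductions are. Hence they span $W_d$ for every $d$, and $u\in\Pc_q$, a contradiction.
\end{proof}

\begin{cor}
Let $u\in U_q^{\otimes n}$ be locally finite. Suppose that $u$ commutes with the $R$-matrix of one pure pseudo-Anosov braid on all tensor products of finite dimensional type one modules. Then $u\in\Pc_q$. In particular, $u$ commutes with the $R$-matrix of every pure braid.
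\end{cor}

\begin{proof}
These modules separate the elements of $U_q^{\otimes n}$. By (Q3), $u$ is therefore an element of $\Lc$ fixed by the braid, and Theorem~\ref{thm-quantum} applies.
\end{proof}

\section{Comparison with the rank one case}
\label{sect-example}

For $G=SL_2$ the principal locus is the whole moduli space. The shadow of a function can be taken to consist of the multicurves in its expansion, each with weight $\frac12$. A multicurve disjoint from the invariant lamination of $\varphi$ is visibly a product of peripheral traces, so for functions on the character variety Section~\ref{sect-twist} is not needed. One recovers the description of the action through multicurves used in~\cite{CM12}.

In higher rank, the trace in $V(\la)$ along an essential simple closed curve $\gamma$ has degree $|\la|\,i(\gamma,\Delta)$. The upper bound is clear, and the lower bound follows by restricting to the principal locus. For a general function, however, the shadow retains only the degree. For example, a pair of pants carries no essential simple closed curves other than those parallel to its boundary, while its generic relative $G$-character varieties have dimension $\dim G-3r$, which is positive as soon as $r\ge2$. Proposition~\ref{prop-trans} is what guarantees that, inside a surface carrying a pseudo-Anosov class, these extra functions are detected by simple closed curves as well.

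\end{document}
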